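\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\ent}{\operatorname{ent}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ff}{\mathfrak{f}}

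\begin{document}

\title[Absence of bi-infinite ground states]{Absence of bi-infinite ground states for directed polymers in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the zero-temperature directed polymer in a marked Poisson environment on $\R\times\R^d$, we prove that almost surely there is no bi-infinite ground state (bigeodesic). The result holds for every $d\geq1$, for all directions at once, and without unproved hypotheses. It follows from a quantitative estimate: the probability that a unit cube contains the midpoint of some ground state of length $2N$ and bounded velocity is at most $N^{-c}$. Along a subsequence it is at most $N^{-d\chi+o(1)}$, where $\chi>0$ is the upper fluctuation exponent. The proof combines an entropy argument for the growth of fluctuations with a linear programming duality that takes the place of planarity.
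\end{abstract}

\maketitle

\section{Introduction}

A directed polymer is a path that is pulled straight by its own elasticity and pushed sideways by a random potential; see \cite{comets} for background. At low temperature the potential is expected to prevail. A path of length $n$ should then wander a distance $n^\xi$ with $\xi>\frac12$, its energy should fluctuate by $n^\chi$ with $\chi=2\xi-1$, and it should be confined to a few narrow corridors. This picture lies behind the work of Gu and Henderson \cite{gh}, who derived a PDE hierarchy for the endpoint distribution and found super-diffusion in a nonlocal equation suggested by it.

The same picture predicts the answer to one of the oldest questions about random optimal paths. At zero temperature the polymer is a ground state, or geodesic. Can a doubly infinite path be a ground state on each of its finite pieces? The question goes back to Furstenberg in the setting of first-passage percolation \cite{kesten}. A heuristic argument of Newman, reproduced in \cite{adh}, says that the answer is no, and that the reason is precisely the inequality $\xi>\frac12$.

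In the plane the problem is now well understood. After partial results such as \cite{licea,damron}, bigeodesics were ruled out for exponential last-passage percolation in \cite{bhs,bbs}, and a recent preprint rules them out for planar first-passage percolation \cite{openai}. All of these works rely on the ordering of planar paths. In higher dimensions, the closest result is due to Alexander \cite{alexander}. He excludes bigeodesics under unproved hypotheses, which say roughly that the limit shape is uniformly curved and that the fluctuations grow like a positive power of the distance, with matching concentration. We know of no published unconditional result with two or more space dimensions.

This paper settles the question in every dimension for the polymer in a Poisson environment. The model is that of Bakhtin, Cator and Khanin \cite{bck}, with random marks on the points and with any number of space dimensions.

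\subsection{Main result}

Let $d\geq1$ and let $\Pi$ be a Poisson process of unit intensity on $\R\times\R^d$. The first coordinate is time. Each point $p\in\Pi$ carries an independent mark $\omega_p>0$. We assume that the common law of the marks has a density $q$, and that for some $\lambda,\Lambda>0$,
\begin{equation}\label{e.marks}
\bE e^{\lambda\omega}<\infty,\qquad q(u)\leq\Lambda\,\bP(\omega>u)\quad\text{for all }u>0.
\end{equation}
Exponential marks are the basic example. The energy of an absolutely continuous path $\gamma:[s,t]\to\R^d$ is
\[
H(\gamma)=\sum_{p\in\gamma}\omega_p-\frac12\int_s^t|\dot\gamma_r|^2dr,
\]
where the sum runs over the points of $\Pi$ of the form $(r,\gamma_r)$ with $s<r<t$. Let $F(s,x;t,y)$ be the supremum of $H$ over paths from $(s,x)$ to $(t,y)$. A maximizing path is a \emph{ground state}. A path $\gamma:\R\to\R^d$ is a \emph{bi-infinite ground state} if its restriction to every compact interval is a ground state.

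\begin{theorem}\label{t.main}
For every $d\geq1$, almost surely there is no bi-infinite ground state.
\end{theorem}

\subsection{A quantitative estimate and an application}

For $A\geq1$ and an integer $N$, define
\[
\rho_N(A)=\bP\left(\begin{array}{c}\text{some ground state $\gamma$ on $[-N,N]$ satisfies}\\ \gamma_0\in[0,1]^d\ \text{ and }\ |\gamma_{\pm N}-\gamma_0|\leq AN\end{array}\right).
\]
This is the density of the ``highways'' of length $2N$, with the endpoints and the direction left free. Write $F_n=F(0,0;n,0)$ and
\[
\chi=\limsup_{n\to\infty}\frac{\log\Var F_n}{2\log n}.
\]

\begin{theorem}\label{t.density}
For every $d\geq1$ there is $c>0$ such that, for every $A\geq1$,
\begin{equation}\label{e.poly}
\rho_N(A)\leq N^{-c}\qquad\text{for all large }N.
\end{equation}
Moreover $\chi>0$, and
\begin{equation}\label{e.sharp}
\liminf_{N\to\infty}\frac{\log\rho_N(A)}{\log N}\leq-d\chi.
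\end{equation}
\end{theorem}

Theorem~\ref{t.main} has a direct meaning for the randomly forced Hamilton--Jacobi equation, which is the inviscid form of the KPZ equation. Call $\mathfrak h:\Z\times\R^d\to\R$ an \emph{eternal solution} if
\[
\mathfrak h(t,y)=\sup_{x}\big[\mathfrak h(s,x)+F(s,x;t,y)\big]\qquad\text{for all integers }s<t.
\]
A path is a \emph{characteristic} of $\mathfrak h$ if $\mathfrak h(t,\gamma_t)-\mathfrak h(s,\gamma_s)=H(\gamma|_{[s,t]})$ for all integers $s<t$ in its domain. Each such piece of a characteristic is a ground state, which gives the following.

\begin{corollary}\label{c.hj}
Almost surely, no eternal solution has a characteristic that is defined for all times.
\end{corollary}

In the language of the Burgers equation, every particle is eventually absorbed by a shock, in all eternal solutions simultaneously. On a compact space the opposite is true, and a global minimizer organizes the whole dynamics \cite{ekms,ik}. See \cite{bk} for a discussion of the two settings.

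\subsection{Discussions}

Newman's heuristic runs as follows. Ground states of length $n$ joining two boxes of side $n^\xi$ should merge into a few highways, so they hit a given unit cube at the middle time with probability about $n^{-d\xi}$. There are $n^{d(1-\xi)}$ essentially different directions. The total density is therefore about
\[
n^{d(1-2\xi)}=n^{-d\chi}.
\]
The estimate \eqref{e.sharp} gives this rate as an upper bound, along a subsequence.

Three things stand between the heuristic and a proof. One has to show that $\chi>0$. One has to find scales at which fluctuations really behave like a power, although no exponent is known to exist. Finally, one has to count highways without planarity. The following remarks describe how each is handled and where the ideas come from.

\begin{remark}
The lower bounds on fluctuations in \cite{np,bc,wuthrich} are confined to the plane. In Section~\ref{s.var} we prove the polynomial bound that we need by comparing two entropies. One measures how much the far future says about the present position of the ground state. The other measures how much the energy varies when the marks on a piece of the ground state are resampled. Both are monotone in the scale, and the second must grow at every scale at which the first barely changes. Telescoping an entropy over scales is a familiar device, see for instance \cite{bdky,hochman}.
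\end{remark}

\begin{remark}
We work at scales where the size of the fluctuations sets a record against a power weight. These are P\'olya peaks, and record scales are used for a related purpose in \cite{bss}. We prove that at such scales the left tail has the same size as the exponential moments, up to a small power of $n$. This replaces the concentration hypothesis of \cite{alexander}.
\end{remark}

\begin{remark}
Bounding the number of disjoint geodesics by the van den Berg--Kesten (BK) inequality goes back to \cite{bhs}, and applying it to unusually fast segments is an idea of \cite{alexander}. The difficulty is that distinct ground states need not be disjoint, since they may cross in a dense web. We use the integrality of network flows to turn a bound on disjoint paths into a system of \emph{prices} on the points of $\Pi$. The total price is small, yet every fast segment pays at least $1$. The number of midpoints is then at most the square of the total price.
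\end{remark}

\begin{remark}
The model is invariant under shears, so its limit shape is an exact parabola, and this is essential for us. Our results do not cover lattice models, for which curvature remains open. They do not cover positive temperature either, in particular the Brownian polymer of \cite{gh}, because the flow argument uses ground states. We make no attempt to estimate the constant $c$ in \eqref{e.poly}.
\end{remark}

\subsubsection*{Organization of the paper}
Section~\ref{s.basic} collects basic properties of ground states. Section~\ref{s.density} proves Theorems~\ref{t.main} and \ref{t.density}, given a lower bound on the variance, which is proved in Section~\ref{s.var}. Appendix~\ref{s.crude} contains the proof of a crude concentration estimate.

\subsection{Notation and conventions}

(i) The constants $c,C>0$ may change from line to line. They depend only on $d$, on the law of the marks, and on the parameter $a$ of Section~\ref{s.density}.

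(ii) We write $\|Y\|=\inf\{b>0:\bE e^{|Y|/b}\leq2\}$ for the exponential Orlicz norm.

(iii) Times are integers, except for the times of points of $\Pi$. A pair of endpoints is written $u=(s,x;t,y)$, and $|u|=|s|+|t|+|x|+|y|$.

(iv) $\Ent(Y\,|\,\cF)$ is the conditional Shannon entropy of a discrete variable. For a real variable, $\ent(Y\,|\,\cF)$ is the differential entropy of its conditional law given $\cF$, which is a random quantity.

\section{Ground states and the shear symmetry}\label{s.basic}

Almost surely, the points of $\Pi$ have distinct, non-integer times. Lemma~\ref{l.crude}(i) below confines nearly optimal paths to a bounded set, so ground states exist. A ground state is linear between the points of $\Pi$ that it visits, and its subpaths are ground states. Since the marks have a density, almost surely the ground state is unique whenever each endpoint is either fixed or a point of $\Pi$. For $s<r<t$,
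\begin{equation}\label{e.comp}
F(s,x;t,y)=\max_z\big[F(s,x;r,z)+F(r,z;t,y)\big].
\end{equation}
In particular $\bE F_n$ is superadditive, and $f=\lim_n\bE F_n/n=\sup_n\bE F_n/n$ lies in $(0,\infty)$. Define
\[
X(s,x;t,y)=F(s,x;t,y)+\frac{|y-x|^2}{2(t-s)}-f(t-s),\qquad X_n=X(0,0;n,0).
\]
Then $\bE X_n\leq0$. The law of the environment is invariant under translations and under the shears $(r,z)\mapsto(r,z+rv)$, and $X$ is unchanged when the environment and the endpoints are sheared together. Hence, for fixed $s,t,x_0,y_0$,
\begin{equation}\label{e.shear}
\big(X(s,x_0+x;t,y_0+y)\big)_{x,y}\stackrel{\rm law}{=}\big(X(0,x;t-s,y)\big)_{x,y}.
\end{equation}
We measure fluctuations by
\[
\sigma(m)=1+\Big\|\sup_{|x|,|y|\leq\sqrt d}|X(0,x;m,y)|\Big\|,\qquad\sigma^*(m)=\max_{k\leq m}\sigma(k).
\]

\begin{lemma}\label{l.crude}
(i) Let $G_n$ be the supremum of $\sum_{p\in\gamma}\omega_p-\frac14\int_0^n|\dot\gamma|^2$ over paths on $[0,n]$ with $\gamma_0=0$. Then $\bE e^{\lambda G_n}\leq C^n$.

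(ii) We have $\sigma(n)\leq Cn^{4/5}$.
\end{lemma}

The proof is in Appendix~\ref{s.crude}. For $n\geq3$, let $\Omega_n$ be the event that
\begin{equation}\label{e.omega}
|X(u)|\leq\sigma(t-s)\log n\,\log(n+|u|)\qquad\text{for all }u=(s,x;t,y).
\end{equation}
By \eqref{e.shear} and a union bound over times and pairs of unit cubes, $\bP(\Omega_n^c)$ decays faster than every power of $n$. The next lemma is the usual consequence of curvature, as in \cite{np}.

\begin{lemma}\label{l.straight}
On $\Omega_n$, let $\gamma$ be a ground state with endpoints $u=(s,x;t,y)$. Let $s<r<t$, and let $D$ be the difference between $\gamma_r$ and the linear interpolation of the endpoints at time $r$. Then
\[
|D|^2\leq C\min(r-s,t-r)\,\sigma^*(t-s)\log n\,\log(n+|u|).
\]
\end{lemma}

\begin{proof}
By \eqref{e.comp} and the definition of $X$,
\[
\frac{(t-s)|D|^2}{2(r-s)(t-r)}=X(s,x;r,\gamma_r)+X(r,\gamma_r;t,y)-X(u).
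\]
The left side is at least $|D|^2/(2\min(r-s,t-r))$. The right side is at most $3\sigma^*(t-s)\log n\log(n+3|u|+|D|)$. By Lemma~\ref{l.crude}(ii) this forces $|D|\leq(n+|u|)^C$, and substituting this bound in the logarithm gives the claim.
\end{proof}

\section{Density of highways: proofs of Theorems~\ref{t.main} and \ref{t.density}}\label{s.density}

\subsection{Statement of the main estimates and their application}

The first estimate is proved in Section~\ref{s.var}.

\begin{proposition}\label{p.var}
There is $c>0$ such that $\Var F_n\geq n^c$ for all large $n$.
\end{proposition}

For $a\in(0,\frac45)$, call $n$ \emph{$a$-regular} if $\sigma(n)\geq n^a$ and
\begin{equation}\label{e.regular}
\sigma(m)\leq\sigma(n)\max\big\{(m/n)^a,(m/n)^{9/10}\big\}\qquad\text{for all }m\geq1.
\end{equation}
The second estimate is proved in Sections~\ref{s.tail}--\ref{s.count}.

\begin{proposition}\label{p.main}
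Fix $a\in(0,\frac45)$, $A\geq1$ and $\eps>0$. For every sufficiently large $a$-regular $n$, there is $T\in[n,n^{1+\eps}]$ such that
\[
\rho_T(A)\leq n^\eps\sigma(n)^{-d}.
\]
\end{proposition}

Regular scales are easy to find.

\begin{lemma}\label{l.regular}
Let $a\in(0,\frac45)$ and $\delta>0$. If $m_0$ is large and $\sigma(m_0)\geq m_0^{a+\delta}$, then there is an $a$-regular $n\in[m_0^\delta,m_0^{10}]$.
\end{lemma}

\begin{proof}
Set $w(m)=m^a$ for $m\leq m_0$, and $w(m)=m_0^a(m/m_0)^{9/10}$ for $m\geq m_0$. By Lemma~\ref{l.crude}(ii), $\sigma(m)/w(m)\to0$, so this ratio has a maximizer $n$. Then $\sigma(m)\leq\sigma(n)w(m)/w(n)$, which gives \eqref{e.regular}. Also $\sigma(n)\geq m_0^\delta w(n)\geq m_0^\delta n^a$. Comparing with $\sigma(n)\leq Cn^{4/5}$ gives both $n\geq m_0^\delta$ and $n\leq Cm_0^9$.
\end{proof}

We also need to compare velocities on different scales. Let $\gamma$ be a ground state on $[0,m']$ and let $m<m'\leq2m$. By Lemmas~\ref{l.crude}(ii) and \ref{l.straight}, on $\Omega_n$,
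\begin{equation}\label{e.velocity}
\Big|\frac{\gamma_m-\gamma_0}{m}-\frac{\gamma_{m'}-\gamma_0}{m'}\Big|\leq Cm^{-1/10}\big(\log n\,\log(n+m+|\gamma_0|+|\gamma_{m'}|)\big)^{1/2}.
\end{equation}
The same holds for negative times.

\begin{proof}[Proof of Theorem~\ref{t.density}]
We have $\sigma(m)\geq c(\Var F_m)^{1/2}$. By Proposition~\ref{p.var}, $\chi>0$, and there is $a>0$ with $\sigma(m)\geq m^{2a}$ for large $m$.

Given a large $N$, apply Lemma~\ref{l.regular} with $\delta=a$ and $m_0=\lfloor N^{1/20}\rfloor$. Then apply Proposition~\ref{p.main} with $\eps=a/2$ and with $A+1$ in place of $A$. We obtain $n\geq N^{a/21}$ and $T\in[n,N]$ with $\rho_T(A+1)\leq n^{-a/2}$.

On $\Omega_N$, let $\gamma$ be a ground state as in the definition of $\rho_N(A)$. By Lemma~\ref{l.straight}, $|\gamma_t|\leq N^2$ for $|t|\leq N$. Summing \eqref{e.velocity} along a dyadic chain from $T$ to $N$ gives
\[
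|\gamma_{\pm T}-\gamma_0|\leq(A+CT^{-1/10}\log N)\,T\leq(A+1)T.
\]
Thus $\rho_N(A)\leq\rho_T(A+1)+\bP(\Omega_N^c)$, which proves \eqref{e.poly}.

For \eqref{e.sharp}, take any $a\in(0,\chi)$ and $\delta=(\chi-a)/2$. There are arbitrarily large $m_0$ with $\sigma(m_0)\geq m_0^{a+\delta}$, hence arbitrarily large $a$-regular $n$. For $\eps<da$, Proposition~\ref{p.main} gives arbitrarily large $T$ with $\rho_T(A)\leq T^{(\eps-da)/(1+\eps)}$. Let $\eps\to0$ and $a\to\chi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Almost surely $\Omega_n$ holds for some $n$. Let $\gamma$ be a bi-infinite ground state and set $b_m=|\gamma_m-\gamma_0|/m$. By \eqref{e.velocity},
\[
b_{2m}\leq b_m+C_{\gamma,n}\,m^{-1/20}(1+b_{2m}).
\]
So $b_{2^k}$ is bounded in $k$, and the same holds for negative times. Hence there are an integer $A$ and a lattice cube such that the event defining $\rho_{2^k}(A)$, translated to that cube, occurs for every $k$. For each $A$ and each cube, this has probability zero by \eqref{e.poly}.
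\end{proof}

\subsection{Continuity and the left tail at a regular scale}\label{s.tail}

For the rest of this section, $\eta>0$ is small and $n$ is $a$-regular and large, depending on $\eta$ and $A$. The constants $C$ do not depend on $\eta$ or $A$. We write
\[
\Omega=\Omega_n,\quad\sigma=\sigma(n),\quad L=\sqrt{n\sigma},\quad\hat\sigma(m)=\sigma\max\big\{(m/n)^a,(m/n)^{9/10}\big\}.
\]
Thus $\sigma^*\leq\hat\sigma$ and $n^a\leq\sigma\leq Cn^{4/5}$. The length $L$ is the natural transversal scale.

\begin{lemma}\label{l.modulus}
Fix $\kappa\in(0,a/4]$. For large $n$, the following holds on $\Omega$. If $u=(s,x;t,y)$ and $u'=(s,x';t,y')$ satisfy
\[
n^{1-\kappa}\leq t-s\leq n,\qquad|u|,|u'|\leq n^2,\qquad|x-x'|,|y-y'|\leq Ln^{-3\kappa/a},
\]
then $|X(u)-X(u')|\leq\sigma n^{-\kappa}$.
\end{lemma}

\begin{proof}
Let $\tau=\lceil n^{1-2\kappa/a}\rceil\leq(t-s)/3$. Then $\hat\sigma(\tau)\leq2\sigma n^{-2\kappa}$, and the displacements $\zeta_1=x'-x$ and $\zeta_2=y'-y$ satisfy $|\zeta_i|\leq\sqrt{\tau\sigma}\,n^{-2\kappa}$.

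Let $\gamma$ be a ground state for $u$, and let $v=(y-x)/(t-s)$. Write
\[
\gamma_{s+\tau}=x+\tau v+D_1,\qquad\gamma_{t-\tau}=y-\tau v+D_2.
\]
By Lemma~\ref{l.straight}, $|D_i|\leq C\sqrt{\tau\sigma}\log n$. Replace the first and last pieces of $\gamma$, each of duration $\tau$, by ground states from $(s,x')$ and to $(t,y')$. The $X$-values of these pieces change by at most $C\hat\sigma(\tau)\log^2n$. Their parabolic terms change by
\[
-v\cdot(\zeta_2-\zeta_1)+\frac{\zeta_1\cdot D_1+\zeta_2\cdot D_2}{\tau}-\frac{|\zeta_1|^2+|\zeta_2|^2}{2\tau}.
\]
The parabola in $X(u')$ exceeds the one in $X(u)$ by at least $v\cdot(\zeta_2-\zeta_1)$, which cancels the first term. Therefore $X(u')\geq X(u)-C\sigma n^{-2\kappa}\log^2n$. Exchanging $u$ and $u'$ finishes the proof.
\end{proof}

The norm $\sigma$ could in principle be due to very rare events. The next lemma shows that this does not happen at a regular scale. Set $\ell=\lfloor n^{1-\eta}\rfloor$.

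\begin{lemma}\label{l.tail}
There is $C_1\geq1$ such that, with $\theta=C_1\eta$ and $h=\sigma n^{-\theta}$,
\[
\bP(X_\ell\leq-4h)\geq2n^{-2\theta}.
\]
\end{lemma}

\begin{proof}
Let $K=\lceil n/\ell\rceil\leq3n^\eta$ and $t_j=\min(j\ell,n)$. For $1\leq j\leq K$, define the independent nonnegative variables
\[
Y_j=\sup_{x,y}\Big[|X(t_{j-1},x;t_j,y)|-\frac{|x|^2+|y|^2}{2nK}\Big].
\]
We claim that
\begin{equation}\label{e.slabs}
\sup_{|x|,|y|\leq\sqrt d}|X(0,x;n,y)|\leq\sum_{j=1}^KY_j+C.
\end{equation}
For the lower bound on $X$, concatenate ground states along the straight line. For the upper bound, let $z_j$ be the position of a ground state at time $t_j$. Then $X(0,x;n,y)$ equals the sum of the $X$-values of the $K$ pieces, minus
\[
\sum_j\frac{|z_j-z_{j-1}|^2}{2(t_j-t_{j-1})}-\frac{|y-x|^2}{2n}\ \geq\ \frac1n\max_j|z_j|^2-C\ \geq\ \sum_j\frac{|z_{j-1}|^2+|z_j|^2}{2nK}-C.
\]
This proves \eqref{e.slabs}.

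Summing over pairs of unit cubes and using \eqref{e.shear}, we get $\bE\exp(Y_j/\hat\sigma(\ell))\leq n^C$. By Jensen's inequality,
\[
\|Y_j\|\leq m:=C\sigma n^{-a\eta}\log n.
\]
For $0<\mu\leq1/(4m\log n)$, splitting at $Y_j=4m\log n$ gives $\bE e^{\mu Y_j}\leq1+2\mu\bE Y_j+2n^{-2}$. With $1/\mu=4m\log n+8\sum_j\bE Y_j$, it follows that $\bE e^{\mu\sum_jY_j}\leq2$. By \eqref{e.slabs},
\begin{equation}\label{e.sigmabound}
\sigma\leq C+4m\log n+8\sum_{j=1}^K\bE Y_j.
\end{equation}

We have $\bE Y_K\leq Cm$. Now let $j<K$. On $\Omega$, the supremum defining $Y_j$ may be restricted to $|x|,|y|\leq Ln^\eta$, since the expression is negative elsewhere. This region has a net of mesh $Ln^{-6\eta/a}$ with at most $n^{C\eta}$ points. Lemma~\ref{l.modulus} with $\kappa=2\eta$, together with \eqref{e.shear} and $\bE[Y_j;\Omega^c]\leq1$, gives
\[
\bE Y_j\leq n^{C\eta}\,\bE|X_\ell|+\sigma n^{-2\eta}+1.
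\]
So \eqref{e.sigmabound} becomes $\sigma\leq n^{C\eta}\bE|X_\ell|+o(\sigma)$, that is, $\bE|X_\ell|\geq\sigma n^{-C_0\eta}$ for some constant $C_0$.

Since $\bE X_\ell\leq0$, the negative part satisfies $\bE X_\ell^-\geq\frac12\sigma n^{-C_0\eta}$. Also $\bE X_\ell^2\leq C\sigma^2$. By the Paley--Zygmund inequality,
\[
\bP\big(X_\ell\leq-\tfrac14\sigma n^{-C_0\eta}\big)\geq cn^{-2C_0\eta}.
\]
The lemma follows with $C_1=C_0+1$.
\end{proof}

\subsection{Prices}

Tile $\R^d$ by closed cubes of diameter $b=Ln^{-6\theta/a}$. A \emph{cell} is a triple $(j,Q,Q')$, where $j\in\Z$ and $Q,Q'$ are cubes of the tiling, and where $j\ell$, $Q$ and $Q'$ lie within distance $n^2/10$ of the origin. A \emph{fast crossing} of the cell is a ground state from some $(j\ell,x)$ to some $((j+1)\ell,y)$, with $x\in Q$, $y\in Q'$ and
\[
X(j\ell,x;(j+1)\ell,y)\geq-h.
\]

\begin{lemma}\label{l.prices}
Fix a cell. On $\Omega$, outside an event of probability $e^{-n^\theta}$, there are numbers $\pi_p\geq0$, indexed by the points of $\Pi$ with times in $(j\ell,(j+1)\ell)$, such that
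\[
\sum_p\pi_p\leq n^{5\theta},\qquad\sum_{p\in\gamma}\pi_p\geq1\quad\text{for every fast crossing }\gamma.
\]
\end{lemma}

\begin{proof}
Let $x_0,y_0$ be the centers of $Q,Q'$, and let $v=(y_0-x_0)/\ell$. We abbreviate $X(j\ell,x;(j+1)\ell,y)$ to $X(x,y)$. For a finite nonempty set $S$ of points of $\Pi$ in the time slab of the cell, let $\mathcal K(x,S,y)$ be the kinetic energy of the polygonal path from $(j\ell,x)$ through $S$ to $((j+1)\ell,y)$. Define
\[
w(S)=\sum_{p\in S}\omega_p+\max_{x\in Q,\,y\in Q'}\big[v\cdot(y-x)-\mathcal K(x,S,y)\big]-\tfrac12\ell|v|^2-f\ell+3h.
\]
We have the identity
\[
v\cdot(y-x)-\tfrac12\ell|v|^2=\frac{|y-x|^2}{2\ell}-\frac{|y-x-\ell v|^2}{2\ell},
\]
and the last fraction is at most $2b^2/\ell\leq h$. Consequently,
\begin{equation}\label{e.w}
w(S)\leq\sup_{Q\times Q'}X+3h\quad\text{for all }S,\qquad w(\gamma\cap\Pi)\geq h\quad\text{for fast }\gamma.
\end{equation}
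Here $\gamma\cap\Pi$ is nonempty, since otherwise $X(x,y)\leq-f\ell<-h$.

\emph{Step 1: there are few disjoint sets of positive weight.} Let $\mathcal B$ be the event that $w(S)>0$ for some $S$. It is increasing in the marked point process. On $\mathcal B\cap\Omega$, \eqref{e.w} and Lemma~\ref{l.modulus} with $\kappa=2\theta$ give $X(x_0,y_0)>-4h$. By \eqref{e.shear} and Lemma~\ref{l.tail},
\[
\bP(\mathcal B)\leq1-2n^{-2\theta}+\bP(\Omega^c)\leq1-n^{-2\theta}.
\]
The BK inequality for marked Poisson processes \cite{vdb} says that an increasing event occurs $k$ times, on disjoint sets of points, with probability at most the $k$th power of its probability. We apply it in bounded regions and let the regions increase. Outside an event of probability $e^{-n^\theta}$, there are thus at most $n^{3\theta}$ disjoint sets with $w>0$. On $\Omega$, each has $w\leq C\sigma\log^2n\leq n^{2\theta}h$. Hence
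\[
W:=\max\Big\{\sum_iw(S_i):S_1,S_2,\dots\text{ pairwise disjoint}\Big\}\leq n^{5\theta}h.
\]

\emph{Step 2: duality.} By Lemma~\ref{l.crude}(i), only finitely many sets have $w(S)>0$. Consider the linear program
\[
\text{maximize }\sum_S\varphi_S\,w(S)\quad\text{subject to}\quad\varphi_S\geq0,\quad\sum_{S\ni p}\varphi_S\leq1\ \text{ for every }p.
\]
List $S=\{p_1,\dots,p_k\}$ in order of time. Then $w(S)$ is the sum of a function of $p_1$, a function of $p_k$, the marks $\omega_{p_i}$, and a function of each pair $(p_i,p_{i+1})$. This is why we linearized the parabola. So the program is a maximum weight flow problem in a finite acyclic network with unit vertex capacities.

Such a problem has an integral optimal solution \cite{schrijver}, so its value is $W$. By linear programming duality, there are $\pi'_p\geq0$ with $\sum_p\pi'_p=W$ and $\sum_{p\in S}\pi'_p\geq w(S)$ for every $S$. In view of \eqref{e.w}, we may take $\pi_p=\pi'_p/h$.
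\end{proof}

\subsection{Counting midpoints: proof of Proposition~\ref{p.main}}\label{s.count}

Set $J=\lceil n^{20\theta}\rceil$ and $T=J\ell$, so that $n\leq T\leq n^{1+21\theta}$. Let $\Omega'$ be the part of $\Omega$ on which Lemma~\ref{l.prices} provides prices for all cells. There are polynomially many cells, so $1-\bP(\Omega')$ decays faster than every power of $n$. We work on $\Omega'$.

Let $\Gamma$ be the set of ground states on $[-T,T]$ with $\gamma_0\in[0,L]^d$ and $|\gamma_{\pm T}-\gamma_0|\leq AT$. Assign to $\gamma\in\Gamma$ a point $v\in(L/T)\Z^d$ nearest to $(\gamma_T-\gamma_{-T})/2T$. This splits $\Gamma$ into at most $(CAT/L)^d$ classes $\Gamma_v$. By Lemma~\ref{l.straight},
\[
|\gamma_t-tv|\leq CL+C\sqrt{T\hat\sigma(2T)}\log n\leq Ln^{21\theta}\qquad\text{for }\gamma\in\Gamma_v,\ |t|\leq T.
\]
Hence the pieces $\gamma|_{[j\ell,(j+1)\ell]}$ of all the paths in $\Gamma_v$ use at most $n^{C\theta}$ cells. Adding the prices of these cells gives prices $\pi^v_p$ with $\sum_p\pi^v_p\leq n^{C\theta}$.

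Each $\gamma\in\Gamma_v$ has a fast piece at positive times. Indeed, by convexity of the parabola and \eqref{e.omega},
\[
\frac1J\sum_{j=0}^{J-1}X\big(j\ell,\gamma_{j\ell};(j+1)\ell,\gamma_{(j+1)\ell}\big)\geq\frac{X(0,\gamma_0;T,\gamma_T)}{J}\geq-C\sigma J^{-1/10}\log^2n\geq-h.
\]
In the same way it has a fast piece at negative times. Therefore
\[
\sum\big\{\pi^v_p\,\pi^v_{p'}:\ p,p'\in\gamma,\ p\text{ before time }0,\ p'\text{ after time }0\big\}\geq1.
\]
The ground state from $p$ to $p'$ is unique, so each pair $(p,p')$ in this sum determines $\gamma_0$. Choose one path for each value of $\gamma_0$ and add the inequalities. No pair is counted twice, and we get
\[
\#\{\gamma_0:\gamma\in\Gamma_v\}\leq\Big(\sum_p\pi^v_p\Big)^2\leq n^{C\theta}.
\]
Summing over $v$, the paths in $\Gamma$ have at most $n^{C\theta}(n/L)^d$ midpoints.

The box $[0,L]^d$ contains $\lfloor L\rfloor^d$ unit lattice cubes. By translation invariance, each contains such a midpoint with probability $\rho_T(A)$. Thus
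\[
\rho_T(A)\leq Cn^{C\theta}\Big(\frac{n}{L^2}\Big)^d+1-\bP(\Omega')\leq n^{C\theta}\sigma^{-d}.
\]
Since $\theta=C_1\eta$, it remains to take $\eta$ small. \qed

\section{Growth of fluctuations: proof of Proposition~\ref{p.var}}\label{s.var}

\subsection{Statement of the key inequality and its application}

In this section $n$ is large and $\gamma$ is the ground state from $(0,0)$ to $(n,0)$. We define two entropies.

Let $\cF_r$ be generated by the positions of all points of $\Pi$ and by the marks of those with time at most $r$. Let $z_t$ be the last point of $\Pi$ on $\gamma$ before time $t$, or $(0,0)$ if there is none. For $0\leq t\leq r\leq n$, set
\[
e(t,r)=\Ent(z_t\,|\,\cF_r).
\]
This is nonincreasing in $r$. The part of $\gamma$ before $z_t$ is the ground state from $(0,0)$ to $z_t$, so it is determined by $z_t$ and $\cF_t$. In particular, so is $z_{t'}$ for every $t'<t$.

For a set of times $I$, let $\cG_I$ be generated by the positions of all points, the set $\gamma\cap\Pi$, and all marks except those on $\gamma$ with times in $I$. Let $\cN$ be the event that $\gamma$ visits a point of $\Pi$ in every interval $[k,k+\lceil\sqrt n\rceil]\subset[0,n]$. It belongs to every $\cG_I$. For $I$ containing such an interval up to its endpoints, set
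\[
\Phi(I)=\bE\big[\1_{\cN}\,\ent(F_n\,|\,\cG_I)\big].
\]
This is nondecreasing in $I$, because conditioning reduces entropy.

\begin{lemma}\label{l.entropy}
We have $\bP(\cN)\to1$, and
\[
0\leq e(t,r)\leq C\log n,\qquad-C\leq\Phi(I)\leq C+\tfrac12\log(1+\Var F_n)\leq C\log n.
\]
\end{lemma}

\begin{proof}
On $\Omega_n$, Lemma~\ref{l.straight} gives $|\gamma_k|\leq n^2$ for all $k$. A piece of $\gamma$ of duration $m=\lceil\sqrt n\rceil$ without points has $X\leq-fm$, which contradicts $|X|\leq Cm^{4/5}\log^2n$. So $\Omega_n\subset\cN$.

Since $F_n\geq0$, we have $\int|\dot\gamma|^2\leq4G_n$ and $\sup|\gamma|\leq2\sqrt{nG_n}$. Rank the points of $\Pi$ in $[0,n]\times\R^d$ by their distance from the time axis, with $(0,0)$ placed first. By Lemma~\ref{l.crude}(i), the rank of $z_t$ has mean at most $n^C$. A positive integer variable $Y$ satisfies $\Ent(Y)\leq C+2\bE\log Y$, so $e(t,r)\leq C\log n$.

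Condition on the positions, on $\gamma\cap\Pi$, and on all marks except one mark $\omega_p$ on $\gamma$. The only constraint on $\omega_p$ is that it exceeds a threshold. By \eqref{e.marks}, its conditional density is at most $\Lambda$, and $F_n-\omega_p$ is fixed. Hence, on $\cN$, the law of $F_n$ given $\cG_I$ has density at most $\Lambda$, and its entropy is at least $-\log\Lambda$. The upper bound holds because the Gaussian law maximizes entropy for a given variance, together with Jensen's inequality.
\end{proof}

Given integers $k\geq0$ and $m\geq\sqrt n$ with $k+4m\leq n$, put
\[
t_0=k,\quad r_0=k+m,\quad t=k+2m,\quad r=k+3m,
\]
and
\[
B=(r_0,t],\qquad B'=(r,r+m],\qquad I=(r_0,r+m].
\]
Define
\begin{align*}
\mathcal I(k,m)&=\big[e(t_0,r_0)-e(t_0,r)\big]+\big[e(t,r)-e(t_0,r)\big],\\
\Delta(k,m)&=2\Phi(I)-\Phi(B)-\Phi(B').
\end{align*}

\begin{lemma}\label{l.key}
For large $n$, we have $\Delta(k,m)\geq c\exp(-C\,\mathcal I(k,m))$.
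\end{lemma}

\begin{proof}[Proof of Proposition~\ref{p.var}]
Let $\bar e(m)$ and $\bar\Phi(m)$ be the averages of $e(k,k+m)$ and $\Phi((k,k+m])$ over $0\leq k\leq n/2$. We use the scales $m=3^j\in[n^{1/2},n^{3/4}]$. By Lemma~\ref{l.entropy}, shifting $k$ by $O(m)$ changes these averages by $o(1)$. So the averages over $k$ of $\mathcal I(k,m)$ and $\Delta(k,m)$ are
\[
2\big[\bar e(m)-\bar e(3m)\big]+o(1)\qquad\text{and}\qquad2\big[\bar\Phi(3m)-\bar\Phi(m)\big]+o(1).
\]
There are at least $c\log n$ scales, and $\bar e$ is nonincreasing with values in $[0,C\log n]$. Therefore $\bar e(m)-\bar e(3m)\leq C$ for at least half of the scales. For these, Lemma~\ref{l.key} and Jensen's inequality give $\bar\Phi(3m)-\bar\Phi(m)\geq c$. For the others, this difference is nonnegative. Summing over scales and using Lemma~\ref{l.entropy}, we get $\log(1+\Var F_n)\geq c\log n-C$.
\end{proof}

\subsection{Proof of Lemma~\ref{l.key}}

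Let $U$ and $V$ be the sums of the marks on $\gamma$ with times in $B$ and $B'$. Set $S=U+V$ and $\cH=\cG_{B\cup B'}$, so that $F_n-S$ is $\cH$-measurable. Step~1 shows that if $\Delta$ is small, then $U$ and $V$ are very strongly dependent. Step~2 shows that $\mathcal I$ limits their dependence. Step~3 compares the two.

\medskip
\emph{Step 1: $U$ is much more spread out than $U+V$.} Work conditionally on $\cH$, on the event $\cN$. Let $\mu,\alpha,\beta$ be the laws of $S,U,V$. Let $\tau$ be the total variation distance between the law of $(S,U)$ and $\mu\otimes\alpha$, plus that between the law of $(S,V)$ and $\mu\otimes\beta$.

The difference $\Phi(B\cup B')-\Phi(B)$ is the mean, over $\cN$, of the conditional mutual information between $S$ and the marks on $\gamma$ in $B'$. The same holds with $B$ and $B'$ exchanged. Since $\Phi(B\cup B')\leq\Phi(I)$, Pinsker's inequality gives
\begin{equation}\label{e.pinsker}
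\bE[\1_{\cN}\tau^2]\leq\Delta.
\end{equation}

Write $\check\mu$ for the reflection of $\mu$. The identities $U=S-V$ and $V=S-U$ show that $\alpha$ is close to $\mu*\check\beta$ and that $\check\beta$ is close to $\check\mu*\alpha$. The two errors add up to at most $\tau$. Hence $\alpha$ is within $\tau$ of $\alpha*\mu*\check\mu$. By iteration, it is within $j\tau$ of $\alpha*(\mu*\check\mu)^{*j}$ for every $j\geq1$.

The measure $\mu$ has a density. Let $\mathcal J$ be the interval between its first and third quartiles. Then $\mu(\mathcal J)=\frac12$, and every interval of length $|\mathcal J|/2$ has $\mu$-mass at most $\frac34$. By the Kolmogorov--Rogozin inequality \cite{petrov}, this implies that $\mu^{*j}$ gives mass at most $Cj^{-1/2}$ to every interval of length $|\mathcal J|$. Further convolution preserves this bound. So $\alpha$ gives mass at most $j\tau+Cj^{-1/2}$ to every translate of $\mathcal J$. Optimizing over $j$, we find that on $\cN$,
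\begin{equation}\label{e.spread}
\bP(U+V\in\mathcal J\,|\,\cH)=\tfrac12,\qquad\sup_{v\in\R}\bP(U+v\in\mathcal J\,|\,\cH)\leq C\tau^{1/3}.
\end{equation}

\medskip
\emph{Step 2: the marks in $B$ say little about the future.} Split the data into three parts.
\begin{itemize}
\item $x$ is the vector of marks on $\gamma$ with times in $B$, so $U=U(x)$ is the sum of its entries.
\item $\fa$ consists of the positions of all points, the list of the points of $\gamma$ before time $t$, and all marks before time $r$ other than $x$.
\item $\ff$ consists of the marks after time $r$. We write $\bP_0$ for their product law.
\end{itemize}
Fix the value of $\fa$. It determines $z=z_t$ and $z^0=z_{t_0}$. Call $x$ \emph{admissible} if the listed path is the unique ground state from $(0,0)$ to $z$. For admissible $x$, define
\begin{align*}
E(x)&=\{\ff:\text{the ground state from $(0,0)$ to $(n,0)$ is unique and has }z_t=z\},\\
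E_0(x)&=\{\ff:\text{every ground state from $(0,0)$ to $(n,0)$ has }z_{t_0}=z^0\}.
\end{align*}
Set
\[
P(x)=\bP_0(E(x)),\qquad P_0(x)=\bP_0(E_0(x)),\qquad P_*=\bP(z_{t_0}=\cdot\,|\,\cF_{r_0})(z^0).
\]
Note that $P\leq P_0$, and that $P_*$ depends only on $\fa$, because $B$ lies after $r_0$. Given $(\fa,x)$, the law of $\ff$ is $\bP_0(\cdot\,|\,E(x))$.

Evaluated at the true data, $P$ and $P_0$ are the conditional probabilities of the values of $z_t$ and $z_{t_0}$ given $\cF_r$. Hence
\[
\bE\log\frac{P_0}{P_*}=e(t_0,r_0)-e(t_0,r),\qquad\bE\log\frac{P_0}{P}=e(t,r)-e(t_0,r).
\]
Also $\bP(P_0<e^{-s}P_*)\leq e^{-s}$ for $s>0$, so the negative part of $\log(P_0/P_*)$ has mean at most $1$. Let $M=10(\mathcal I+2)$, and call an admissible $x$ \emph{good} if
\[
P(x)\geq e^{-M}P_*\qquad\text{and}\qquad P_0(x)\leq e^MP_*.
\]
By Markov's inequality applied to $|\log(P_0/P_*)|+\log(P_0/P)$,
\begin{equation}\label{e.good}
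\bP(x\text{ is not good})\leq\tfrac1{10}.
\end{equation}

The main observation is that, for admissible $x$ and $x'$,
\begin{equation}\label{e.mono}
U(x)\leq U(x')\quad\Longrightarrow\quad E(x)\subset E_0(x').
\end{equation}
This is trivial if no listed point lies in $B$. Otherwise, let $\ff\in E(x)$, and let $\gamma$ be the ground state for $(\fa,x,\ff)$. Replacing $x$ by $x'$ does not lower the energy of $\gamma$. It does not change the energy of a path that avoids the listed points in $B$, and such a path was strictly worse than $\gamma$. So every ground state for $(\fa,x',\ff)$ visits a listed point in $B$. Since $x'$ is admissible, it follows the listed path up to that point. Therefore it has $z_{t_0}=z^0$, which proves \eqref{e.mono}.

Choose good vectors $x^1,x^2,\dots$ with $U(x^i)$ nondecreasing to the supremum of $U$ over good vectors. Take a constant sequence if the supremum is attained. Let $E^*=\liminf_iE_0(x^i)$. By \eqref{e.mono}, $E^*$ contains $E(x)$ for every good $x$. By Fatou's lemma, $\bP_0(E^*)\leq e^MP_*$. So $\nu=\1_{E^*}\bP_0/(e^MP_*)$ has mass at most $1$, and conditionally on $\fa$,
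\begin{equation}\label{e.dom}
\1_{\{x\text{ good}\}}\,\bP(dx,d\ff)\leq e^{2M}\,\bP(dx)\,\nu(d\ff).
\end{equation}
If there is no good vector, take $\nu=0$.

\medskip
\emph{Step 3: conclusion.} We keep $\fa$ fixed. The part of $\gamma$ after $z$ is the ground state from $z$ to $(n,0)$, which is a function of $\ff$ and does not involve $x$. We can therefore rewrite $\ff$ as a pair $(g,y)$. Here $y$ is the vector of marks on $\gamma$ with times in $B'$, and $g$ consists of the later points of $\gamma$ and the remaining marks after time $r$. Then $\cH$ is generated by $(\fa,g)$, so $\cN$, $\mathcal J$ and $\tau$ are functions of $g$. Set
\[
\mathcal A=\cN\cap\{U(x)+V(y)\in\mathcal J\}.
\]

Write $\nu(dg,dy)=\nu(dg)\nu(dy\,|\,g)$ and $\mathfrak m(dx,dg)=\bP(dx)\nu(dg)$. By \eqref{e.dom}, the measure $\1_{\{x\text{ good}\}}\bP(dx,dg)$ has a density $\psi$ with respect to $\mathfrak m$. Since $\mathfrak m$ has mass at most $1$, the event $\{x\text{ good},\ \psi<\frac1{10}\}$ has probability at most $\frac1{10}$. On $\{\psi\geq\frac1{10}\}$ we have $\mathfrak m\leq10\,\bP(dx,dg)$. Using \eqref{e.dom} and then \eqref{e.spread}, for each fixed $y$,
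\begin{align*}
\bP\big(\mathcal A,\ x\text{ good},\ \psi\geq\tfrac1{10}\,\big|\,\fa\big)&\leq10e^{2M}\int\1_{\mathcal A}\,\bP(dx,dg)\,\nu(dy\,|\,g)\\
&\leq Ce^{2M}\,\bE[\1_{\cN}\tau^{1/3}\,|\,\fa].
\end{align*}
Thus
\[
\bP(\mathcal A\,|\,\fa)\leq\bP(x\text{ is not good}\,|\,\fa)+\tfrac1{10}+Ce^{2M}\,\bE[\1_{\cN}\tau^{1/3}\,|\,\fa].
\]
Now average over $\fa$. By \eqref{e.spread} and Lemma~\ref{l.entropy}, $\bP(\mathcal A)=\frac12\bP(\cN)\geq\frac25$ for large $n$. With \eqref{e.good} and \eqref{e.pinsker}, we obtain
\[
\tfrac25\leq\tfrac15+Ce^{2M}\Delta^{1/6}.
\]
Hence $\Delta\geq ce^{-12M}$, as claimed. \qed

\appendix

\section{Proof of Lemma~\ref{l.crude}}\label{s.crude}

The arguments here are standard. Tile space-time by unit cubes.

(i) A path on $[0,n]$ that starts at the origin and has $\int|\dot\gamma|^2=E$ has a graph of length at most $n+\sqrt{nE}$. The cubes it meets form a connected set that touches the origin and has size $k\leq C(n+\sqrt{nE})$. Thus $E\geq k^2/(Cn)-Cn$. There are at most $C^k$ such sets, and for each of them the total mark $\Sigma$ satisfies $\bE e^{\lambda\Sigma}\leq C^k$. Therefore
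\[
\bE e^{\lambda G_n}\leq\sum_kC^k\exp\Big(-\frac{k^2}{Cn}+Cn\Big)\leq C^n.
\]

(ii) We first show that
\begin{equation}\label{e.conc}
\|F_n-\bE F_n\|\leq Cn^{3/4}.
\end{equation}
By (i), there is $C_2$ such that $\bP(G_n>x)\leq e^{-cx}$ for $x\geq C_2n$. Delete the points in every cube whose total mark exceeds $n^{1/4}$. Let $F'$ be the resulting maximal energy among paths from $(0,0)$ to $(n,0)$ with $\int|\dot\gamma|^2\leq4C_2n$. The true ground state has $\int|\dot\gamma|^2\leq4G_n$, so $\bP(F'\neq F_n)\leq Ce^{-cn^{1/4}}$.

An optimal path for $F'$ meets at most $Cn$ cubes. Changing the configuration lowers $F'$ by at most $n^{1/4}$ times the number of those cubes that are changed. Talagrand's inequality \cite{talagrand} states that, for a product measure, $\bP(\mathcal B)\,\bP(d_T(\cdot,\mathcal B)\geq s)\leq e^{-s^2/4}$. Here $d_T(\omega,\mathcal B)$ is the supremum, over unit vectors $\alpha$, of $\inf_{\omega'\in\mathcal B}\sum_i\alpha_i\1_{\{\omega_i\neq\omega_i'\}}$. It yields
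\[
\bP(|F'-\operatorname{med}F'|>x)\leq4\exp\big(-x^2/(Cn^{3/2})\big).
\]
It follows that $\bP(|F_n-\operatorname{med}F'|>x)\leq C\exp(-cx/n^{3/4})$ for $x\leq Cn$. For larger $x$, the same bound follows from $0\leq F_n\leq G_n$. This proves \eqref{e.conc}.

Next, adding straight segments of unit duration shows that, for $|x|,|y|\leq\sqrt d$ and $n\geq3$,
\begin{equation}\label{e.cube}
F(1,0;n-1,0)-d\leq F(0,x;n,y)\leq F(-1,0;n+1,0)+d.
\end{equation}
For $n\leq2$ the upper bound still holds, and the lower bound can be replaced by $-2d$. By \eqref{e.comp}, \eqref{e.shear} and \eqref{e.cube},
\[
F_{2n}\leq\max_{k\in\Z^d}\Big[Y_k+Y_k'-\frac{|k|^2}{2n}\Big]+C,
\]
where each $Y_k$ and $Y_k'$ has the law of $F_{n+2}$. Bounding the maximum by a sum of exponentials and using \eqref{e.conc}, we get
\[
\bE F_{2n}\leq2\bE F_{n+2}+Cn^{3/4}\log(2n).
\]
Thus $a_n=\bE F_{n+4}$ satisfies $a_{2n}\leq2a_n+Cn^{3/4}\log(2n)$. Iterating gives $f\leq a_n/n+Cn^{-1/4}\log(2n)$, and so
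\[
0\leq fn-\bE F_n\leq Cn^{3/4}\log(2n).
\]
Together with \eqref{e.conc} and \eqref{e.cube}, this gives $\sigma(n)\leq Cn^{4/5}$. \qed

\end{document}
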